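# A simple separable nuclear C\*-algebra not isomorphic to its opposite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a simple separable unital AH algebra $A$ with a unique trace such that every $*$-homomorphism $A^{\mathrm{op}}\to A\otimes\mathcal K$ is zero. This answers negatively the question of whether every simple separable nuclear C\*-algebra is isomorphic to its opposite. It follows that the Elliott invariant and the Cuntz semigroup together do not classify simple AH algebras. The algebra has a C\*-diagonal, but it is not Morita equivalent to any untwisted groupoid C\*-algebra. The main tool is a persistence theorem for obstructions to approximate homomorphisms, proved using equivariant localization and Steenrod operations.

## 1. Introduction

The opposite $A^{\mathrm{op}}$ of a C\*-algebra $A$ is the same involutive Banach space with the multiplication reversed. Neither K-theory, traces nor the Cuntz semigroup distinguishes $A$ from $A^{\mathrm{op}}$. It has been a long-standing problem in the classification programme whether a simple separable nuclear C\*-algebra can fail to be isomorphic to its opposite; see [DHP, FH].

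### Previous results

Connes [C] constructed a factor not isomorphic to its opposite. Each of the known C\*-algebraic examples lacks one of the three required properties.

* There are separable continuous-trace examples [P1]. They are not simple.
* Phillips [P2] gave a simple separable example, and Phillips and Viola [PV] gave an exact one. These are not nuclear.
* Farah and Hirshberg [FH] gave simple nuclear examples assuming Jensen's diamond principle. These are not separable. They left open both the separable case and the existence of any simple nuclear example in ZFC.

For simple separable nuclear algebras, weaker asymmetries were known. Dadarlat, Hirshberg and Phillips [DHP] found actions of $\mathbb T$ and $\mathbb Z$ that are not conjugate to their opposite actions. Hirshberg and Phillips [HP1] found a simple AH algebra whose Elliott invariant has an automorphism that does not lift to the algebra.

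### New results

An *AH algebra* here is a sequential inductive limit of algebras $\Gamma(\operatorname{End}P)$, where $P$ is a complex vector bundle over a compact metrizable space. Such algebras are separable and nuclear, and they satisfy the UCT. We write $\mathcal K$ for the compact operators on $\ell^2$.

**Theorem A.** *There is a simple separable unital AH algebra $A$, with a unique tracial state and a C\*-diagonal, such that every $*$-homomorphism $A^{\mathrm{op}}\to A\otimes\mathcal K$ is zero. In particular $A\not\cong A^{\mathrm{op}}$.*

**Corollary B.** *Let $A$ be as in Theorem A.*

1. *$A$ is neither Morita equivalent nor homotopy equivalent to $A^{\mathrm{op}}$.*
2. *The Elliott invariant together with the Cuntz semigroup does not classify simple unital AH algebras with a unique trace, even up to stable isomorphism. In particular, conjecture (WEC) of Perera and Toms [PT] fails for these algebras.*
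3. *$A$ is the reduced C\*-algebra of a twisted principal étale groupoid. It is not Morita equivalent to the full or reduced C\*-algebra of any untwisted locally compact groupoid with Haar system, nor to the complexification of any real C\*-algebra.*

### Method

The inductive system has the shape introduced by Villadsen [V]. Each connecting map is the sum of a pullback and of point evaluations twisted by a line bundle over a projective space. Systems of this kind have recently been used by Toms [T] and by Elliott, Li and Niu [ELN]. In [V, T], an Euler class forces a matrix function to be block diagonal somewhere. We need to control maps defined on an entire algebra, and we use two ingredients.

The first is a persistence theorem (Theorem 3.1). Approximate homomorphisms $D\to\Gamma(\operatorname{End}E)$ are sections of a bundle of approximate representations of $D$. Suppose that this bundle has no section even at the level of mod $p$ cohomology. We show that this remains true after adding to $E$ any prescribed number of copies of the Hopf bundle over $\mathbb{CP}^N$, provided $N$ is large. The proof adapts the idea of Dwyer and Wilkerson [DW] that Steenrod operations recover the cohomology of a fixed point set from localized equivariant cohomology.

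The second is an obstruction that detects complex conjugation (Theorem 4.3). We construct a bundle and classes $a_i$, of degree $1$ modulo $4$, such that all even products of the $a_i$ and all Bocksteins $\beta a_i$ are characteristic classes of the bundle. Informally, a map reversing the complex structure must multiply $a_i$ by $\pm\sqrt{-1}$ because of the products, and by $-1$ because of the Bocksteins. A polynomial identity turns this into a contradiction for homomorphisms of any bounded multiplicity. Products of odd classes were used to detect opposites in [DHP, Remark 3.2]. Our use of flag manifolds to study representation spaces follows Baird [Ba] and Hirshberg and Phillips [HP2].

## 2. Cohomological sections

### Conventions

All spaces are compact and metrizable. Vector bundles are complex and Hermitian, of constant positive rank, and $\overline E$ is the conjugate of $E$. Pullbacks along coordinate projections are suppressed. Throughout, $p$ is an odd prime and $H^*$ is Čech cohomology with coefficients in $\mathbb F_p$.

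We use the following standard facts.

* **Continuity** [S, §6.6]. If $R_1\supset R_2\supset\cdots$, then $H^*(\bigcap R_\ell)=\varinjlim H^*(R_\ell)$.
* **Vietoris–Begle** [S, §6.9]. A continuous surjection whose fibres have the cohomology of a point induces an isomorphism on $H^*$.
* **Transfer** [Br, Theorem III.7.2]. If a finite group $G$ of order prime to $p$ acts on $R$, then $H^*(R/G)=H^*(R)^G$.
* **Steenrod operations** [SE]. The Bockstein $\beta$ is a graded derivation that kills reductions of integral classes. The total reduced power $\mathcal P=\sum_{i\ge0}\mathcal P^i$ is a finite sum on each class, and is a natural ring endomorphism of $H^*$. It is injective because $\mathcal P^0=\mathrm{id}$. If $x$ has degree $2$, then $\mathcal Px=x+x^p$.

A *base* is a nonempty space $B$ for which $H^*(B)$ is finite.

**Definition.** Let $B$ be a base and let $f\colon R\to B$ be continuous. A *$p$-section* of $f$ is a degree-preserving unital ring homomorphism $\sigma\colon H^*(R)\to H^*(B)$ that commutes with $\beta$ and $\mathcal P$ and satisfies $\sigma f^*=\mathrm{id}$.

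A continuous section induces a $p$-section. If there is a $p$-section, then $R\neq\emptyset$. If $g\colon R\to R'$ is a map over $B$ and $\sigma$ is a $p$-section for $R$, then $\sigma g^*$ is a $p$-section for $R'$.

**Lemma 2.1.** *Let $R_1\supset R_2\supset\cdots$ be spaces over a base $B$. If each $R_\ell\to B$ has a $p$-section, then so does $\bigcap_\ell R_\ell\to B$.*

*Proof.* Choose $p$-sections $\sigma_\ell$ and a free ultrafilter $\mathcal U$ on $\mathbb N$. By continuity, a class $w\in H^j(\bigcap R_\ell)$ has compatible lifts $w_\ell\in H^j(R_\ell)$ for large $\ell$, and any two such systems of lifts eventually agree. Put $\sigma(w)=\lim_{\mathcal U}\sigma_\ell(w_\ell)$, taking the limit in the finite set $H^j(B)$. Each required identity holds for all large $\ell$, so it holds in the limit. ∎

### Circle actions

For a $\mathbb T$-space $R$, put
$$R_{(N)}=(R\times S^{2N+1})/\mathbb T,$$
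using the diagonal action. Let $\gamma_N=(\mathbb C\times S^{2N+1})/\mathbb T$ be the Hopf line bundle over $\mathbb{CP}^N$, and let $x=c_1(\gamma_N)$.

For fixed $j$, the groups $H^j(R_{(N)})$ stabilize as $N\to\infty$. Their stable value is the Borel cohomology $H^j_{\mathbb T}(R)$. The ring $H^*_{\mathbb T}(R)$ is an $\mathbb F_p[x]$-algebra and carries $\beta$ and $\mathcal P$. For a trivial action it is $H^*(R)[x]$.

Suppose the action is *semifree*, meaning free outside the fixed set $F$. Borel's localization theorem says that the inclusion $\iota\colon F\to R$ induces an isomorphism
$$H^*_{\mathbb T}(R)[x^{-1}]\cong H^*(F)[x^{\pm1}].\tag{2.1}$$

We recall the proof, since our spaces need not be CW complexes. Let $K$ be a compact free $\mathbb T$-space. Each orbit maps equivariantly onto $\mathbb T\subset\mathbb C$, and this map extends to an equivariant map $K\to\mathbb C$ by Tietze's theorem and averaging. By compactness, some $m$ of these maps have no common zero. They give a nowhere vanishing section of $\gamma_N^{\oplus m}$ over every $K_{(N)}$, so $x^m=0$ in $H^*_{\mathbb T}(K)$. The Mayer–Vietoris sequence now shows that restriction from $R$ to any closed invariant neighbourhood of $F$ becomes an isomorphism after inverting $x$. Continuity gives (2.1).

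**Proposition 2.2.** *Let $\mathbb T$ act semifreely on $R$ with fixed set $F$, and let $R\to B$ be an invariant map to a base. If $R_{(N)}\to B\times\mathbb{CP}^N$ has a $p$-section for infinitely many $N$, then $F\to B$ has a $p$-section.*

*Proof.* Write $C=H^*(B)$. The given $p$-sections yield maps
$$H^*_{\mathbb T}(R)\longrightarrow H^*(R_{(N)})\longrightarrow C[x]/(x^{N+1}).$$
In each fixed degree, the target is eventually the corresponding homogeneous part of $C[x]$, which is finite. Take the limit along a free ultrafilter on the given set of integers $N$. We obtain a degree-preserving unital $C[x]$-algebra homomorphism
$$\sigma_\infty\colon H^*_{\mathbb T}(R)\to C[x]$$
that commutes with $\beta$ and $\mathcal P$. By (2.1), it induces a degree-preserving unital $C[x]$-algebra homomorphism
$$\tau\colon H^*(F)[x]\to C[x^{\pm1}],\qquad \tau\iota^*=\sigma_\infty .$$

We claim that $\tau$ takes values in $C[x]$. Put $g=1+x^{p-1}$. Then $\mathcal Px=xg$, and $g$ is not a zero divisor in $C[x^{\pm1}]$.

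Given $w\in H^*(F)[x]$, choose $k\geq0$ and $v\in H^*_{\mathbb T}(R)$ with $\iota^*v=x^kw$. Put $h=\sigma_\infty(v)=x^k\tau(w)\in C[x]$. Then
$$\mathcal Ph=\sigma_\infty(\mathcal Pv)=\tau(\mathcal P(x^kw))=x^kg^k\,\tau(\mathcal Pw).\tag{2.2}$$
Suppose that $h=\sum_{j\ge l}c_jx^j$ with $c_j\in C$, $c_l\neq0$ and $l<k$. Then $\mathcal Ph=\sum_{j\geq l}\mathcal P(c_j)x^jg^j$. Cancel $g^l$ in (2.2) and reduce modulo $g$. This gives
$$\mathcal P(c_l)x^l=0\quad\text{in }C\otimes\big(\mathbb F_p[x^{\pm1}]/(g)\big).$$
The second tensor factor is a nonzero ring in which $x$ is invertible. Hence $\mathcal P(c_l)=0$, and so $c_l=0$, a contradiction. Thus $x^k$ divides $h$ in $C[x]$, which proves the claim.

Now (2.2) reads $x^kg^k\mathcal P(\tau w)=x^kg^k\tau(\mathcal Pw)$, so $\tau$ commutes with $\mathcal P$. Since $\beta x=0$, we also have
$$x^k\beta(\tau w)=\beta h=\sigma_\infty(\beta v)=x^k\tau(\beta w),$$
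so $\tau$ commutes with $\beta$. The composite
$$H^*(F)\hookrightarrow H^*(F)[x]\xrightarrow{\ \tau\ }C[x]\xrightarrow{\ x\mapsto0\ }C$$
is therefore a $p$-section. ∎

## 3. Persistence of obstructions

Let $D$ be a separable unital C\*-algebra. Fix finite sets $\mathcal F_1\subset\mathcal F_2\subset\cdots$ with dense union in $D$. A unital completely positive (ucp) map $\psi$ on $D$ is *$\ell$-multiplicative* if
$$\|\psi(aa')-\psi(a)\psi(a')\|\le1/\ell\qquad(a,a'\in\mathcal F_\ell).$$
The $\ell$-multiplicative ucp maps $D\to M_h$ form a compact metrizable space in the point-norm topology, on which $U(h)$ acts by conjugation. For a bundle $E$ of rank $h$ over $B$, form the associated bundle
$$R_\ell(D,E)=\{(b,\psi): b\in B,\ \psi\colon D\to\operatorname{End}(E_b)\text{ is ucp and $\ell$-multiplicative}\}.$$
These compact spaces over $B$ decrease with $\ell$. Their intersection is
$$R_\infty(D,E)=\{(b,\pi): b\in B,\ \pi\colon D\to\operatorname{End}(E_b)\text{ is a unital $*$-homomorphism}\}.$$
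An $\ell$-multiplicative ucp map $D\to\Gamma(\operatorname{End}E)$ gives a continuous section of $R_\ell(D,E)\to B$.

**Theorem 3.1.** *Let $E$ be a bundle over a base $B$, and let $\ell,e\ge1$. Suppose that $R_\ell(D,E)\to B$ has no $p$-section. Then, for all sufficiently large $N$,*
$$R_\ell(D,E\oplus\gamma_N^{\oplus e})\to B\times\mathbb{CP}^N$$
*has no $p$-section.*

*Proof.* Let $\zeta\in\mathbb T$ act on $E\oplus\mathbb C^e$ by $1\oplus\zeta$, and on $R=R_\ell(D,E\oplus\mathbb C^e)$ by conjugation. We have
$$E\oplus\gamma_N^{\oplus e}=\big((E\oplus\mathbb C^e)\times S^{2N+1}\big)/\mathbb T .$$
Hence $R_\ell(D,E\oplus\gamma_N^{\oplus e})=R_{(N)}$ as spaces over $B\times\mathbb{CP}^N$.

For $\zeta\neq1$, the commutant of $1\oplus\zeta$ is $\operatorname{End}(E_b)\oplus M_e$. So the action is semifree, and its fixed set $F$ consists of the pairs $(b,\psi)$ for which $\psi$ has block diagonal range. Taking the first block defines a map $F\to R_\ell(D,E)$ over $B$. Therefore $F\to B$ has no $p$-section. Apply Proposition 2.2. ∎

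The tolerance $\ell$ does not change in Theorem 3.1. This will allow us to pass to an inductive limit without any semiprojectivity assumption on $D$.

## 4. An obstruction that detects conjugation

### Preliminaries

For a bundle $E$, let $s_j(E)\in H^{2j}$ be the $j$-th power sum of its Chern roots, with $s_0(E)=\operatorname{rank}E$. These classes are additive in $E$. If $L$ is a line bundle, then
$$s_j(\overline E\otimes L)=\sum_{l=0}^j(-1)^l\binom jl s_l(E)\,c_1(L)^{j-l}.\tag{4.1}$$

**Lemma 4.1 (splitting).** *Let $G$ be a bundle of rank $\rho$ over $Y$, and put $D=\Gamma(\operatorname{End}G)$. Let $E$ be a bundle of rank $t\rho$ over $B$, where $1\le t<p$, and put $R=R_\infty(D,E)$.*

*There is a space $\widetilde R\to R$ with a fibre-preserving action of the symmetric group $\mathfrak S_t$, together with maps $\lambda_1,\dots,\lambda_t\colon\widetilde R\to Y$ permuted by $\mathfrak S_t$ and line bundles $L_1,\dots,L_t$ over $\widetilde R$, such that:*

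1. *pullback identifies $H^*(R)$ with $H^*(\widetilde R)^{\mathfrak S_t}$;*
2. *the pullback of $E$ to $\widetilde R$ is isomorphic to $\bigoplus_{\alpha=1}^t\lambda_\alpha^*G\otimes L_\alpha$.*

*Proof.* Let $\widetilde R$ consist of the tuples $(b,\pi,e_1,\dots,e_t)$, where $(b,\pi)\in R$ and the $e_\alpha\in\operatorname{End}(E_b)$ are mutually orthogonal projections of rank $\rho$ commuting with $\pi(D)$. This space is compact, and $\mathfrak S_t$ acts by permuting the projections.

The irreducible representations of $D$ are the point evaluations, and all have dimension $\rho$. So $\pi(\cdot)e_\alpha$ is equivalent to evaluation at a unique point $\lambda_\alpha\in Y$. This point varies continuously, because $\varphi(\lambda_\alpha)=\rho^{-1}\operatorname{Tr}(\pi(\varphi)e_\alpha)$ for $\varphi\in C(Y)$.

The ranges of $e_\alpha$ form a bundle $E_\alpha$ over $\widetilde R$. The formula $a(\lambda_\alpha)\mapsto\pi(a)e_\alpha$ defines an isomorphism of algebra bundles $\operatorname{End}(\lambda_\alpha^*G)\to\operatorname{End}(E_\alpha)$. By Schur's lemma its intertwiners form a line subbundle $L_\alpha\subset\operatorname{Hom}(\lambda_\alpha^*G,E_\alpha)$. Evaluation gives $\lambda_\alpha^*G\otimes L_\alpha\cong E_\alpha$, which proves (2).

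Suppose the distinct irreducible constituents of $\pi$ have multiplicities $m_1,\dots,m_k$. These sum to $t$, and $\pi(D)'\cong\bigoplus_i M_{m_i}$. The fibre of $\widetilde R/\mathfrak S_t\to R$ over $(b,\pi)$ is therefore
$$\prod_i \mathrm{Fl}_{m_i}/\mathfrak S_{m_i},\qquad \mathrm{Fl}_m=U(m)/\mathbb T^m .$$
For $m<p$, transfer shows that $\mathrm{Fl}_m/\mathfrak S_m$ has cohomology only in even degrees. The action of $\mathfrak S_m$ is free and $\chi(\mathrm{Fl}_m)=m!$, so the quotient has Euler characteristic $1$. It thus has the cohomology of a point. Vietoris–Begle and transfer now give (1). ∎

We need two facts about polynomials.

**Lemma 4.2.**

(a) *Let $c_1,\dots,c_m$ be positive integers whose sum is less than $p$. The ideal of $\mathbb F_p[\xi_1,\dots,\xi_m]$ generated by $\sum_\alpha c_\alpha\xi_\alpha^j$, for $1\le j\le m$, contains every monomial of degree greater than $m(m-1)/2$.*

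(b) *Let $p\equiv3\pmod4$ and $1\le t<p$. There is a polynomial $\Psi\in\mathbb F_p[w_0,w_1,\dots,w_t]$, homogeneous of weight $2^t$ when $w_0$ has weight $1$ and $w_j$ has weight $2j$ for $j\geq1$, such that*
$$\Psi\Big(\sum_{\alpha=1}^t\xi_\alpha,\ \sum_{\alpha=1}^t\xi_\alpha^2,\ \sum_{\alpha=1}^t\xi_\alpha^4,\ \dots,\ \sum_{\alpha=1}^t\xi_\alpha^{2t}\Big)=0$$
*identically, while $\Psi\big(-t,\,-t,\,t,\dots,(-1)^tt\big)\neq0$.*

*Proof.* (a) Suppose the generators have a nonzero common zero over $\overline{\mathbb F}_p$. Group together its equal nonzero coordinates. The Vandermonde determinant shows that the sum of the $c_\alpha$ over each group is zero modulo $p$, which is impossible.

So the generators are a homogeneous system of parameters, and hence a regular sequence. The Hilbert series of the quotient is $\prod_{j=1}^m(1-s^j)/(1-s)$, which is a polynomial of degree $m(m-1)/2$.

(b) Consider
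$$\prod_{\varepsilon\in\{\pm1\}^t}\Big(w_0-\sum_\alpha\varepsilon_\alpha\xi_\alpha\Big).$$
As a polynomial in $w_0$, its coefficients are symmetric polynomials in $\xi_1^2,\dots,\xi_t^2$. Since $p>t$, Newton's identities express the product as $\Psi(w_0,\sum\xi_\alpha^2,\dots,\sum\xi_\alpha^{2t})$, with $\Psi$ homogeneous of the stated weight. The product vanishes when $w_0=\sum\xi_\alpha$.

Choose $\mathbf i\in\mathbb F_{p^2}$ with $\mathbf i^2=-1$. Setting $w_0=-t$ and all $\xi_\alpha=\mathbf i$ gives
$$\Psi\big(-t,-t,t,\dots,(-1)^tt\big)=\prod_\varepsilon\Big(-t-\mathbf i\sum_\alpha\varepsilon_\alpha\Big).$$
No factor vanishes, because $\mathbf i\notin\mathbb F_p$ and $t\ne0$ in $\mathbb F_p$. ∎

### The obstruction

**Theorem 4.3.** *Let $P$ be a bundle of rank $r$ over a finite-dimensional space $X$, and let $T\ge1$ be an integer. There are an odd prime $p$, a connected finite-dimensional base $Z$, and a direct sum $V$ of line bundles over $Z$, with the following property.*

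*For any $N\ge1$, let*
$$P'=P\oplus(V\otimes\gamma_N)^{\oplus r}\quad\text{over}\quad Y=X\times Z\times\mathbb{CP}^N,$$
*and let $D=\Gamma(\operatorname{End}P')^{\mathrm{op}}$. Then, for $1\le k\le Tr$, the map*
$$R_\infty\big(D,(\mathbb C\oplus V)^{\oplus k}\big)\to Z$$
*has no $p$-section.*

*Proof.* **Step 1: numerical choices.** Put
$$\Delta=\dim X,\qquad \nu=2^T,\qquad \kappa=2T^2(T\Delta+1),\qquad M=2(\kappa+\Delta+\nu).$$
For $1\le i\le\nu$ and $I\subset\{1,\dots,\nu\}$, put
$$n_i=2^iM+1,\qquad n_I=\sum_{i\in I}n_i=M\sum_{i\in I}2^i+|I| .$$
Since $\nu+1<2M$, uniqueness of binary expansions shows that the numbers $n_I$ and $n_I+1$, as $I$ varies, are all distinct. Define
$$J=\{n_I/2: I\neq\emptyset,\ |I|\text{ even}\}\ \cup\ \{(n_i+1)/2:1\le i\le\nu\}.$$
Then
$$|j-j'|\ge M-\nu/2>\kappa+\Delta\qquad\text{for distinct }j,j'\in J\cup\{0\}.\tag{4.2}$$
Since $M$ is even,
$$n_I/2\equiv|I|/2\pmod 2\quad(|I|\text{ even}),\qquad (n_i+1)/2\equiv1\pmod2.\tag{4.3}$$
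Let $d=\sum_{j\in J}j$. Choose a prime $p\equiv3\pmod4$ with $p>\max\{r,\ \nu,\ T(1+d)\}$.

**Step 2: the space and the bundle.** Let $S=\prod_{i=1}^\nu S^{n_i}$, with its product cell structure. For each $i$, attach an $(n_i+1)$-cell to $S$ by a map of degree $p$ onto the $i$-th coordinate sphere. Call the resulting complex $Z_0$.

The cells of $Z_0$ have the distinct dimensions $n_I$ and $n_i+1$, and its cellular differential vanishes modulo $p$. Let $a_i\in H^{n_i}(Z_0)$ be a generator. Put $b_i=\beta a_i$, and let $a_I=\prod_{i\in I}a_i$, with the factors in increasing order. The $a_I$ are nonzero because their restrictions to $S$ are nonzero. The $b_i$ are nonzero because the attaching maps have degree $p$. Thus the $a_I$ and the $b_i$ form a basis of $H^*(Z_0)$. For $|I|\ge2$ we have $\beta a_I=0$, since there is no cell of dimension $n_I+1$.

For each $j\in J$ there is a map $g_j\colon Z_0\to S^{2j}$ inducing an isomorphism on $H^{2j}$.

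* If $2j=n_i+1$, collapse the complement of the corresponding new open cell.
* If $2j=n_I$, take the projection $S\to\bigwedge_{i\in I}S^{n_i}$. It is constant on every coordinate sphere because $|I|\ge2$. Extend it by a constant on the new cells.

By Bott's theorem, a generator of $\widetilde K^0(S^{2j})$ is represented by a bundle $U_j$ of rank $j$ whose top Chern class is $(j-1)!$ times an integral generator. So $s_j(U_j)$ is $\pm j!$ times a generator. This is nonzero modulo $p$, because $j\le d<p$. The bundle $V_0=\bigoplus_{j\in J}g_j^*U_j$ has rank $d$, and
$$s_j(V_0)\text{ spans }H^{2j}(Z_0)\ \text{ for }j\in J,\qquad s_j(V_0)=0\ \text{ for }j\notin J\cup\{0\}.\tag{4.4}$$

Let $Z\to Z_0$ be the bundle of complete flags in $V_0$, and let $V$ be the pullback of $V_0$. Then $V$ is an orthogonal sum of line bundles. By the projective bundle theorem, $H^*(Z)$ is a free $H^*(Z_0)$-module with a finite basis $\mathcal B\ni1$ consisting of monomials in first Chern classes. We regard $H^*(Z_0)$ as a subring of $H^*(Z)$.

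The odd part of $H^*(Z)$ has basis $\{a_Ih:|I|\text{ odd},\ h\in\mathcal B\}$. The classes $\beta(a_ih)=b_ih$ are linearly independent, and $\beta(a_Ih)=0$ for $|I|\ge3$. Consequently
$$H^{\mathrm{odd}}(Z)\cap\ker\beta\ \subset\ \operatorname{span}\{a_Ih:|I|\ge3,\ h\in\mathcal B\}.\tag{4.5}$$

**Step 3: characteristic classes on the representation space.** Fix $N$ and $k$. Put $E=(\mathbb C\oplus V)^{\oplus k}$ and $R=R_\infty(D,E)$. Suppose that $R\to Z$ has a $p$-section $\sigma$.

Transposition identifies $D$ with $\Gamma(\operatorname{End}\overline{P'})$. Since $R\ne\emptyset$, the rank $k(1+d)$ of $E$ is a multiple of the rank $r(1+d)$ of $P'$. Thus $k=tr$ for an integer $t$ with $1\le t\le T$.

Apply Lemma 4.1 with $G=\overline{P'}$. Let $f\colon\widetilde R\to Z$ be the projection, and put
$$z_\alpha=c_1(L_\alpha),\qquad y_\alpha=z_\alpha-\lambda_\alpha^*c_1(\gamma_N).$$
By Lemma 4.1(2) and (4.1), for every $j\ge1$ we have
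$$tr\,f^*s_j(V)=\sum_{\alpha=1}^t\sum_{l=0}^j(-1)^l\binom jl\Big(\lambda_\alpha^*s_l(P)\,z_\alpha^{j-l}+r\,\lambda_\alpha^*s_l(V)\,y_\alpha^{j-l}\Big)\tag{4.6}$$
in $H^*(\widetilde R)$.

We first show that
$$z_\alpha^\kappa=y_\alpha^\kappa=0\qquad(1\le\alpha\le t).\tag{4.7}$$
Let $\mathfrak n$ be the ideal generated by the classes $\lambda_\alpha^*s_l(P)$ with $l\ge1$. A product of $t\Delta+1$ such classes contains $\Delta+1$ factors with the same index $\alpha$. Since $H^*(X)$ vanishes above degree $\Delta$, it follows that $\mathfrak n^{t\Delta+1}=0$.

We have $2t\le\kappa$, so (4.2) and (4.4) give $s_l(V)=0$ for $1\le l\le2t$. As $r$ is invertible modulo $p$, equation (4.6) yields
$$\sum_\alpha z_\alpha^j+d\sum_\alpha y_\alpha^j\in\mathfrak n\qquad(1\le j\le2t).$$
Lemma 4.2(a) applies with $m=2t$, because $t(1+d)<p$. It shows that $z_\alpha^{2t^2}$ and $y_\alpha^{2t^2}$ lie in $\mathfrak n$. This proves (4.7).

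Now take $j\in J$ in (4.6). A term involving $s_l(P)$ vanishes if $l>\Delta$. It also vanishes if $l\le\Delta$, since then $j-l>\kappa$. A term involving $s_l(V)$ with $l<j$ vanishes as well: either $s_l(V)=0$, or $l\in J\cup\{0\}$ and $j-l>\kappa$. Dividing what remains by $r$, we obtain
$$\sum_\alpha\lambda_\alpha^*s_j(V)=(-1)^j\,t\,f^*s_j(V)\qquad(j\in J).\tag{4.8}$$

**Step 4: the contradiction.** Regard classes on $Z$ as classes on $Y$. By Lemma 4.1(1) we can define
$$\Phi\colon H^*(Z)\to H^*(Z),\qquad \Phi(w)=\sigma\Big(\sum_\alpha\lambda_\alpha^*w\Big).$$
This map is linear, preserves degrees and commutes with $\beta$. By (4.3), (4.4) and (4.8),
$$\Phi(a_I)=(-1)^{|I|/2}\,t\,a_I\quad(|I|\text{ even}),\qquad \Phi(b_i)=-t\,b_i.\tag{4.9}$$
In particular $\beta(\Phi(a_i)+ta_i)=0$. By (4.5),
$$\Phi(a_i)+ta_i\in\operatorname{span}\{a_Ih:|I|\ge3,\ h\in\mathcal B\}.\tag{4.10}$$

Let $\Theta$ be the exterior algebra over $\mathbb F_p$ on generators $\theta_1,\dots,\theta_\nu$ of degree one. Form the graded tensor product of $\Theta$ with each cohomology ring. Extend $\lambda_\alpha^*$, $\sigma$ and $\Phi$ by the identity on $\Theta$. Put
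$$u=\sum_{i=1}^\nu\theta_i\otimes a_i\in\Theta\otimes H^*(Z).$$
The summands have even degree, commute, and have square zero. Since $p>\nu$,
$$u^\nu=\nu!\prod_{i=1}^\nu(\theta_i\otimes a_i)\neq0 .$$

Let $\mathfrak a\subset\Theta\otimes H^*(Z)$ be the ideal generated by $a_1,\dots,a_\nu$. Then $u\in\mathfrak a$ and $\mathfrak a^{\nu+1}=0$. The power $u^{2j}$ involves only the $a_I$ with $|I|=2j$. So (4.9) and (4.10) give
$$\Phi(u^{2j})=(-1)^j\,t\,u^{2j},\qquad \Phi(u)\equiv-tu\pmod{\mathfrak a^2}.\tag{4.11}$$

The elements $\xi_\alpha=\lambda_\alpha^*u$ commute, and their power sums lie in $\Theta\otimes H^*(R)$. Substitute them into the identity of Lemma 4.2(b), and apply the ring homomorphism $\sigma$. This gives
$$\Psi\big(\Phi(u),\Phi(u^2),\Phi(u^4),\dots,\Phi(u^{2t})\big)=0 .$$
By (4.11) and the homogeneity of $\Psi$, it follows that
$$\Psi\big(-t,-t,t,\dots,(-1)^tt\big)\,u^{2^t}\in\mathfrak a^{2^t+1}.$$
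The scalar is nonzero by Lemma 4.2(b). Multiplying by $u^{\nu-2^t}$ gives $u^\nu\in\mathfrak a^{\nu+1}=0$, a contradiction. ∎

## 5. Proof of Theorem A

### The building blocks

Let $X_0$ be a point, and let $P_0=\mathbb C$ and $r_0=1$. For $m\ge1$ we shall choose a prime $p_m$, a connected space $Z_m$, a sum of line bundles $V_m$ of rank $d_m$ over $Z_m$, and positive integers $N_m$ and $\ell_m$. These data determine
$$X_m=X_{m-1}\times Z_m\times\mathbb{CP}^{N_m},\qquad W_m=V_m\otimes\gamma_{N_m},$$
$$P_m=P_{m-1}\oplus(\mathbb C^{r_{m-1}}\otimes W_m),\qquad r_m=\operatorname{rank}P_m=r_{m-1}(1+d_m).$$
We put $A_m=\Gamma(\operatorname{End}P_m)$.

For $1\le n\le m$, let
$$B_{n,m}=Z_n\times\mathbb{CP}^{N_{n+1}}\times\dots\times\mathbb{CP}^{N_m}.$$
For $k\ge1$, define bundles $E_{n,m}(k)$ over $B_{n,m}$ recursively by
$$E_{n,n}(k)=(\mathbb C\oplus V_n)^{\oplus k},\qquad E_{n,m}(k)=E_{n,m-1}(k)\oplus\gamma_{N_m}^{\oplus\, d_m\operatorname{rank}E_{n,m-1}(k)} .$$

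We arrange the following condition for every $m$.

> $(*_m)$ For $1\le n\le m$ and $1\le k\le nr_{n-1}$, the map $R_{\ell_n}\big(A_n^{\mathrm{op}},E_{n,m}(k)\big)\to B_{n,m}$ has no $p_n$-section.

Condition $(*_0)$ is vacuous. Suppose the data have been chosen through stage $m-1$ and that $(*_{m-1})$ holds. Make the choices at stage $m$ in this order.

1. Apply Theorem 4.3 to $P_{m-1}$ over $X_{m-1}$, with $T=m$. This gives $p_m$, $Z_m$ and $V_m$.
2. There are finitely many pairs $(n,k)$ with $n<m$ and $1\le k\le nr_{n-1}$. By $(*_{m-1})$ and Theorem 3.1, we can choose $N_m$ so large that $(*_m)$ holds for all these pairs.
3. The algebra $A_m$ is now defined. Fix finite sets $\mathcal F_\ell\subset A_m^{\mathrm{op}}$ as in Section 3. Theorem 4.3 holds for every $N$, so $R_\infty(A_m^{\mathrm{op}},E_{m,m}(k))\to Z_m$ has no $p_m$-section for $1\le k\le mr_{m-1}$. By Lemma 2.1, for each such $k$ the same is true of some $R_\ell$, and hence of all later ones. Choose $\ell_m$ large enough for all these $k$.

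This establishes $(*_m)$.

### The inductive limit

Choose a sequence in the compact metrizable space $\varprojlim X_m$ all of whose tails are dense. Let $o_m\in X_m$ be the image of its $m$-th term. For each $n$, the images in $X_n$ of the points $o_m$, $m\ge n$, are then dense.

Each $P_m$ comes with an orthogonal decomposition into line bundles. Identify its fibre at $o_m$ unitarily with $\mathbb C^{r_m}$, taking these lines to the coordinate axes. Define unital injective $*$-homomorphisms $\phi_m\colon A_{m-1}\to A_m$ by
$$\phi_m(a)=a\oplus\big(a(o_{m-1})\otimes1_{W_m}\big),$$
where the first summand is pulled back to $X_m$. Let
$$A=\varinjlim(A_m,\phi_m).$$
This is a separable unital AH algebra.

**Simplicity.** Let $0\ne a\in A_n$. Choose $m\ge n$ such that $a$ is nonzero at the image of $o_m$. The image of $a$ in $A_m$ has the pullback of $a$ as a direct summand, so it is nonzero at $o_m$. Its image in $A_{m+1}$ is therefore nonzero at every point, and so generates $A_{m+1}$ as an ideal. Every nonzero closed ideal of $A$ meets some $A_n$ nontrivially. Hence $A$ is simple.

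**The trace.** For self-adjoint $a\in A_m$, let $\hat a\in C(X_m)$ be its pointwise normalized trace. The tracial states of $A_m$ are the integrals of $\hat a$ against probability measures. For $a\in A_{m-1}$,
$$\widehat{\phi_m(a)}=\frac{1}{1+d_m}\,\hat a+\frac{d_m}{1+d_m}\,\hat a(o_{m-1}).$$
So the convex hulls of the ranges of these functions are nested intervals, whose lengths are at least halved at each step. Their common point defines a tracial state on $A$, and there is no other. This trace is faithful because $A$ is simple.

**The diagonal.** A C\*-diagonal is a maximal abelian subalgebra whose normalizers generate the algebra, which is the range of a faithful conditional expectation, and whose pure states extend uniquely [K, R].

Let $C_m\subset A_m$ consist of the sections that are diagonal for the decomposition of $P_m$ into line bundles. Pure states of $C_m$ extend uniquely to $A_m$. Let $\mathcal N_m$ consist of the sections that have, at each point, at most one nonzero entry in each row and each column. These sections normalize $C_m$ and span $A_m$.

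The map $\phi_m$ sends $C_{m-1}$ into $C_m$ and $\mathcal N_{m-1}$ into $\mathcal N_m$, and it intertwines the compressions onto the diagonals. Hence the normalizers of $C=\overline{\bigcup C_m}$ generate $A$. Pure states of $C$ extend uniquely to $A$, so $C$ is maximal abelian. The compressions induce a conditional expectation $A\to C$, which is faithful because it preserves the trace. Thus $C$ is a C\*-diagonal. This is an instance of the inductive limit construction in [L].

### There is no nonzero homomorphism $A^{\mathrm{op}}\to A\otimes\mathcal K$

Suppose that $\vartheta\colon A^{\mathrm{op}}\to A\otimes\mathcal K$ is a nonzero $*$-homomorphism. The nonzero projection $\vartheta(1)$ is Murray–von Neumann equivalent to a projection $q\in M_s(A_{m_0})$, for some $s$ and $m_0$. After conjugating by a partial isometry, we may regard $\vartheta$ as a unital $*$-homomorphism
$$\vartheta\colon A^{\mathrm{op}}\to qM_s(A)q=\overline{\bigcup_{m\ge m_0}\Gamma(\operatorname{End}Q_m)}.$$
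Here $Q_m\subset P_m^{\oplus s}$ is the range of the image of $q$ in $M_s(A_m)$.

Since $X_m$ is connected, $Q_m$ has constant rank $k_m\geq1$. The formula for $\phi_m$ gives
$$Q_m\cong Q_{m-1}\oplus W_m^{\oplus k_{m-1}}\qquad(m>m_0).\tag{5.1}$$
In particular $k_m/r_m$ does not depend on $m$. Choose $n>m_0$ at least as large as this ratio, and put $k=k_{n-1}$. Then $1\le k\le nr_{n-1}$.

We claim that for some $m\ge n$ there is an $\ell_n$-multiplicative ucp map
$$\psi\colon A_n^{\mathrm{op}}\to\Gamma(\operatorname{End}Q_m).$$
It suffices to approximate $\vartheta|_{A_n^{\mathrm{op}}}$ in the point-norm topology by ucp maps into these subalgebras. Since $A_n^{\mathrm{op}}$ is nuclear, this restriction is a point-norm limit of composites of ucp maps
$$A_n^{\mathrm{op}}\to M_h\to qM_s(A)q .$$
The Choi matrix of the second map is a positive element of $M_h(qM_s(A)q)$. Approximate it by a positive element of $M_h(\Gamma(\operatorname{End}Q_m))$, with $m$ large. This gives a nearby completely positive map $\eta\colon M_h\to\Gamma(\operatorname{End}Q_m)$, with $\eta(1)$ close to $1$. Replacing $\eta$ by $\eta(1)^{-1/2}\eta(\cdot)\eta(1)^{-1/2}$ makes it unital. This proves the claim.

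Embed $B_{n,m}$ in $X_m$ by fixing a point in each of the remaining factors, namely $X_{n-1}$, $\mathbb{CP}^{N_n}$ and $Z_{n+1},\dots,Z_m$. On this subspace:

* $Q_{n-1}$ restricts to the trivial bundle of rank $k$;
* $W_n$ restricts to $V_n$;
* $W_j$ restricts to $\gamma_{N_j}^{\oplus d_j}$ for $n<j\le m$.

By (5.1), $Q_m$ therefore restricts to $E_{n,m}(k)$. Composing $\psi$ with restriction to $B_{n,m}$ gives a continuous section of
$$R_{\ell_n}\big(A_n^{\mathrm{op}},E_{n,m}(k)\big)\to B_{n,m},$$
and hence a $p_n$-section. This contradicts $(*_m)$ and completes the proof of Theorem A. ∎

## 6. Proof of Corollary B

(1) Morita equivalent separable C\*-algebras are stably isomorphic [BGR]. A stable isomorphism would embed $A^{\mathrm{op}}$ in $A\otimes\mathcal K$, contrary to Theorem A. A homotopy equivalence $A^{\mathrm{op}}\to A$ would be the zero map. Then $\mathrm{id}_A$ would be homotopic to zero, which is impossible for a nonzero unital algebra.

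(2) The map $a\mapsto a^*$ is an isometric, unital, conjugate-linear $*$-ring isomorphism $A\to A^{\mathrm{op}}$. Applied entrywise to matrices, it preserves projections, unitaries, homotopies, positivity and Cuntz subequivalence. It also preserves the trace of every self-adjoint element. It therefore induces compatible isomorphisms of the Elliott invariants and of the Cuntz semigroups, in both versions $W$ and $\mathrm{Cu}$, and these preserve the class of the unit.

Conjecture (WEC) in [PT] asserts that, for simple separable unital nuclear algebras, every such isomorphism of invariants is induced by a $*$-isomorphism. By (1), $A$ and $A^{\mathrm{op}}$ are not even stably isomorphic.

(3) A separable C\*-algebra with a C\*-diagonal is the reduced algebra of a twisted principal étale groupoid [K, R].

The full and reduced C\*-algebras of an untwisted groupoid are isomorphic to their opposites [BS]. So is the complexification of a real C\*-algebra, because it has a conjugate-linear automorphism. If $A$ were Morita equivalent to an algebra $B$ with $B\cong B^{\mathrm{op}}$, then $A^{\mathrm{op}}$ would be Morita equivalent to $B^{\mathrm{op}}$, and hence to $A$. This contradicts (1). ∎

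**Remark.** Simple separable unital nuclear $\mathcal Z$-stable C\*-algebras satisfying the UCT are classified by K-theory and traces; see [STW]. Hence $A\otimes\mathcal Z\cong A^{\mathrm{op}}\otimes\mathcal Z$, and $A$ is not $\mathcal Z$-stable. Any simple separable unital nuclear example that was $\mathcal Z$-stable would have to fail the UCT. We do not know whether there is an example of stable rank one.
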